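\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{theo}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathsf G}
\newcommand{\sH}{\mathsf H}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sT}{\mathsf T}
\newcommand{\sU}{\mathsf U}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\epsilon}
\newcommand{\La}{\Lambda}
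\newcommand{\Bun}{{\rm Bun}}
\newcommand{\Iw}{{\rm Iw}}
\newcommand{\ad}{{\rm ad}}
\newcommand{\Ht}{{\rm Ht}}
\newcommand{\mass}{{\rm mass}}
\newcommand{\vol}{{\rm vol}}

\title[Rational points]{Rational points on moduli spaces of bundles over the projective line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the upper bound conjectured by Batyrev and Manin for split smooth projective moduli spaces of parahoric bundles on the projective line over a number field, and a matching anticanonical lower bound when the unstable locus has codimension at least two. The proof combines adelic height integrals with a reduction theory governed by the affine Weyl group.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $F$ be a number field and $\G$ a split simple group of adjoint type over $F$. Shalika, Takloo-Bighash and Tschinkel \cite{STT} count rational points on the wonderful compactification of $\G$ by means of the action of $\G(\A)$. We count points on varieties attached to the loop group of $\G$, which need not be compactifications of homogeneous spaces.

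Fix distinct $t_1,\dots,t_n\in F$, $n\ge1$, and a parahoric type $\tau$ at these points. Let $\Bun_\tau$ be the stack of parahoric $\G$-bundles of type $\tau$ on $\PP^1$. By a {\em split moduli space} we mean a geometrically connected smooth projective variety $X$ which is an open substack of $\Bun_\tau$, such that the universal bundle is Zariski locally trivial on $X\times\{\infty\}$ and on each $X\times\{t_j\}$. A bundle is {\em very stable} if it has no nonzero nilpotent Higgs field. For an open $U\subset X$ and a line bundle $L$ put
$$
\cN(U,L,B)=\#\{x\in U(F)\mid H_L(x)\le B\},
$$
and let $a(L)$ be the infimum of those $a$ for which $aL+K_X$ is pseudo-effective.

\begin{theo}\label{thm:main}
Let $X$ be a split moduli space and $\eps>0$.
\begin{enumerate}
\item For every big line bundle $L$ there is a dense open $U\subset X$ with
$$
\cN(U,L,B)\ll B^{a(L)+\eps}.
$$
If $L=-K_X$ is ample, one can take for $U$ the set of very stable bundles.
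\item If the complement of $X$ in its connected component of $\Bun_\tau$ has codimension at least two, then for every dense open $U\subset X$ and all large $B$
$$
\cN(U,-K_X,B)\gg B^{1-\eps}.
$$
\end{enumerate}
\end{theo}

Part (1) applies to the fine projective moduli spaces of stable parabolic bundles on $\PP^1$, of every rank and every flag type. Orthogonal groups give an example which can be stated without bundles. Let $n=2g+1$, $c_j=\prod_{i\ne j}(t_j-t_i)^{-1}$ and $1\le k\le g-1$. Let $X_k$ be the variety of $k$-dimensional subspaces $\La\subset F^n$ on which
\begin{equation}\label{eqn:quadrics}
\sum_j c_jx_j^2=\sum_j c_jt_jx_j^2=0 .
\end{equation}
Every smooth intersection of two quadrics in $\PP^{2g}$ has this form over a finite extension of its field of definition. The variety $X_k$ is Fano, of dimension $2k(g-k)$. Let $H(\La)$ be the Pl\"ucker height.

\begin{theo}\label{thm:quadrics}
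For all $g$ and $k$ as above, and every sufficiently small dense open $U\subset X_k$,
$$
\#\{\La\in U(F)\mid H(\La)\le B\}=B^{2g-2k-1+o(1)},\qquad B\to\infty .
$$
\end{theo}

For instance, $k=g-2$ gives varieties of dimension $4g-8$ with $B^{3+o(1)}$ points. These results determine the exponent of $B$ only. We do not obtain the asymptotic formula of Manin and Peyre.

The upper bound comes from an inequality with no exceptional set. Let $\Theta(x)$ be the number of integral cotangent vectors at $x$ of length at most $1$. For an ample height $H$ we show that
\begin{equation}\label{eqn:weighted}
\sum_{x\in X(F),\ H(x)\le B}\frac1{H_{-K_X}(x)\,\Theta(x)}\ll B^\eps .
\end{equation}
This inequality makes sense on the whole stack, and we prove it there for every $\G$ (Theorem~\ref{thm:mass}). Without marked points the stack is a union of orbits, and the inequality follows from a height integral. With Borel structures at the marked points the stack has a fibration in projective lines for each affine simple root. Replacing a point by a lowest point of such a line costs only a factor $\log B$ in \eqref{eqn:weighted}. A billiard trajectory in the alcove shows that boundedly many replacements lead to a position in which the Borel structures can be forgotten. Finally, short cotangent vectors are nilpotent, so $\Theta$ is bounded on the very stable locus.

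The conjectures addressed here were formulated in \cite{FMT} and \cite{BM}. For compactifications of groups and homogeneous spaces see \cite{STT}, \cite{GO} and the recent preprint \cite{homog}. Two ranges of Theorem~\ref{thm:quadrics} have been studied before. For $g=2$ it concerns quartic del Pezzo surfaces with a conic bundle, see \cite{BSJ}. Over $\Q$ the circle method gives asymptotic formulas for $k=1$ and $n\ge9$ \cite{KY}, and for $n$ large in terms of $k$ \cite{Brandes}. Square-root cancellation would reach $n>4k+4$, whereas Theorem~\ref{thm:quadrics} covers the whole Fano range $n\ge2k+3$.

The weight in \eqref{eqn:weighted} is the arithmetic form of the tangent space bound for the dimension of a family of curves. Related uses of the tangent lattice appear in \cite{Peyre} and \cite{ESZB}. Our masses are defined by averaging, as in \cite{Bhargava}. The sequences of reflections we use are plays of the numbers game \cite{Mozes}. The description of $X_k$ by orthogonal bundles goes back to \cite{Ramanan}, \cite{Bhosle} and \cite{Casagrande}.

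Part One contains the general tools. Section~\ref{sect:spaces} treats adelic vector spaces, Section~\ref{sect:action} defines masses, and Section~\ref{sect:orbits} bounds the mass of an orbit. Part Two is about bundles. Section~\ref{sect:geometry} sets up the geometry and Section~\ref{sect:reduction} proves the mass inequality; its main step is Proposition~\ref{prop:game}. Section~\ref{sect:lower} constructs rational points, Section~\ref{sect:examples} gives the examples, and Section~\ref{sect:BM} completes the proofs.

\part{Heights and masses}

\section{Adelic vector spaces}\label{sect:spaces}

\subsection{Basic notation}
We write $\A$ for the adeles of $F$, and $F_v$ for the completion at a place $v$. For finite $v$, the ring of integers is $\cO_v$ and its residue field has $q_v$ elements. Absolute values are normalized so that the product formula holds. The letter $C$ denotes a constant which may change from line to line.

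An {\em adelic space} is a finite-dimensional $F$-vector space $V$ with a norm $\|\cdot\|_v$ on each $V\otimes F_v$. At the finite places the norms come from an $\cO_F$-lattice. At an infinite place the norm is a Euclidean or Hermitian norm raised to the power $[F_v:\R]$. Subspaces, quotients, duals and determinants inherit norms. We put
$$
\deg V=-\sum_v\log\|e\|_v,\qquad 0\ne e\in\det V .
$$
A vector, rational or adelic, is {\em $t$-small} if its norm is at most $1$ at all finite places and at most $t$ at all infinite places. Let $\theta(V)\ge1$ be the number of $1$-small vectors in $V$.

\subsection{Small vectors}
In this subsection constants depend only on $F$ and $\dim V$.

\begin{lem}\label{lem:basic}
\begin{enumerate}
\item For $s\ge t$, the $s$-small vectors fall into $O((s/t)^C)$ classes such that differences within a class are $t$-small. Changing the norms at a fixed finite set of places by bounded factors changes $\theta(V)$ by a bounded factor.
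\item For $W\subset V$ one has $\theta(W)\le\theta(V)\ll\theta(W)\theta(V/W)$.
\item $\theta(V)\gg e^{\deg V}$.
\item Let $V$ be a line. Then $\theta(V)\ll1+e^{\deg V}$. If $\deg V\ge-\eta$ with $\eta\ge0$, then $V$ has a nonzero $O(e^\eta)$-small vector, and every class in $(V\otimes\A)/V$ has an $O(e^\eta)$-small representative.
\end{enumerate}
\end{lem}

\begin{proof}
These facts are standard. The first is proved by covering a ball with smaller balls, and implies the second. The third is Blichfeldt's principle. For the fourth, finiteness of the class number and the unit theorem reduce us to finitely many fractional ideals, with all infinite places scaled equally.
\end{proof}

\begin{lem}\label{lem:plane}
Let $\dim V=2$. For a line $\ell\subset V$ put $b(\ell)=\deg V-2\deg\ell$. Some line has $b(\ell)\le C$. Distinct lines satisfy $b(\ell)+b(\ell')\ge0$. The number of lines with $b(\ell)\le T$ is $O(1+e^T)$.
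\end{lem}

\begin{proof}
Scaling the norms does not change $b$. If $\deg V$ is a large constant, there is a nonzero $1$-small vector, and it spans a line of nonnegative degree. The second claim is Hadamard's inequality.

For the third we may assume that there are two such lines. Then any one of them, say $\ell_0$, has $|b(\ell_0)|\le T$. Scale so that $\deg V=T+C$ with $C$ large. Each line counted contains a nonzero $1$-small vector. Both $\ell_0$ and $V/\ell_0$ have nonnegative degree, so $\theta(V)\ll\theta(\ell_0)\theta(V/\ell_0)\ll e^T$.
\end{proof}

\begin{lem}\label{lem:subspaces}
Let $\eta\ge1$. There are $O(e^{C\eta})$ subspaces $W\subset V$ such that $W$ is an iterated extension of lines of degree at least $-\eta$, and $V/W$ is an iterated extension of lines of degree at most $\eta$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:basic}(4) and induction along the filtration, $W$ is spanned by $Ce^\eta$-small vectors. By the product formula, $V/W$ has no nonzero $\frac12e^{-\eta}$-small vector. Hence $W$ contains the span $V_0$ of all $\frac12e^{-\eta}$-small vectors of $V$. By Lemma~\ref{lem:basic}(1), the $Ce^\eta$-small vectors lie in $O(e^{C\eta})$ classes modulo $V_0$, and $W$ is determined by at most $\dim V$ of these classes.
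\end{proof}

\subsection{A sieve}
For the lower bound we need a uniform version of the argument of Ekedahl \cite{Ekedahl}.

\begin{lem}\label{lem:sieve}
Let $f_1,\dots,f_l\in\cO_F[x_1,\dots,x_m]$ have bounded degree and coefficients of size $B^{O(1)}$, with $l$ and $m$ bounded. Assume that their zero set has codimension at least two. Let $f_0\ne0$ be a polynomial over $F$ of bounded degree. For each place $v$ above a prime greater than $2d[F:\Q]$, let $Z_v$ be a proper closed subset of affine $m$-space over the residue field, defined by equations of degree at most $d$, on which $f_1,\dots,f_l$ vanish.

Then for fixed $d,\eps$ and large $B$ there is $\xi\in\Z^m$ with $|\xi|\le B^\eps$, $f_0(\xi)\ne0$, and $\xi\bmod v\notin Z_v$ for all these $v$.
\end{lem}

\begin{proof}
Regard $f_1,\dots,f_l$ as polynomials in $x_{j+1},\dots,x_m$, and let $Z^j$ be the zero set of their coefficients in affine $j$-space. It has codimension at least two. Its projection to affine $(j-1)$-space therefore lies in a hypersurface of bounded degree, and we multiply $f_0$ by equations of these hypersurfaces. Let $Z_v^j$ be the set of geometric points of affine $j$-space whose whole fiber lies in $Z_v$. Thus $Z_v^0$ is empty.

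We choose $\xi_1,\xi_2,\dots$ in turn, so that $f_0(\xi_1,\dots,\xi_j,\cdot)\ne0$ and $(\xi_1,\dots,\xi_j)\notin Z_v^j$ for all $v$. At step $j$ each $v$ excludes at most $d$ residues of $\xi_j$. The specialized equations of $Z^j$ have no common root, so the ideal they generate in $\cO_F[x_j]$ contains a nonzero constant of size $B^{O(1)}$. Only places dividing this constant exclude anything. They lie above $\omega\ll\log B/\log\log B$ rational primes, and each prime excludes a bounded number of classes, at most half of all its classes. By inclusion and exclusion, at least $2^{-\omega}B^\eps-O(C^\omega)=B^{\eps-o(1)}$ integers up to $B^\eps$ survive. The condition on $f_0$ removes $O(1)$ of them.
\end{proof}

\section{Varieties with a group action}\label{sect:action}

\subsection{Setup}
Let $\sH$ be a connected linear group over $F$ with no nontrivial characters over $\bar F$, acting on a smooth quasi-projective variety $R$. Fix a Haar measure on $\sH(\A)$ and a Weil height $\Ht$ for some projective embedding of $R$. Put $\|h\|=\prod_v\max(1,|h_v|_v,|h_v^{-1}|_v)$, computed in a faithful representation. A morphism of quasi-projective varieties increases heights at most polynomially.

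A {\em bounded set} is a compact set $\Omega=\prod_v\Omega_v\subset R(\A)$ with $\Omega_v=R(\cO_v)$ for almost all $v$. We equip each vector bundle with continuous norms over the $\Omega_v$, coming from a model for almost all $v$. Two such choices differ by bounded factors at finitely many places. Up to such factors, isomorphisms and exact sequences of vector bundles respect the norms. Implied constants may depend on $\Omega$ and on these choices.

\begin{defn}
A {\em point over $\Omega$} is a pair $p=(y,h)\in R(F)\times\sH(\A)$ with $hy\in\Omega$, modulo $(y,h)\sim(\gamma y,h\gamma^{-1})$ for $\gamma\in\sH(F)$. Its {\em size} $|p|$ is the infimum of $2\max(\Ht(y),\|h\|)$ over all representatives. We write $\cS(R,\Omega,B)$ for the set of points of size at most $B$. The measure of a set $\cS$ of points is
$$
\mu(\cS)=\int_{\sH(\A)/\sH(F)}\#\{y\mid(y,h)\in\cS\}\,dh .
$$
\end{defn}

An equivariant vector bundle $E$ gives an adelic space $E(p)$, namely the fiber $E_y$ with the norms $e\mapsto\|h_ve\|_v$.

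\begin{lem}\label{lem:size}
\begin{enumerate}
\item For an equivariant line bundle $L$ one has $\deg L(p)=O(\log|p|)$.
\item Let $\pi:R'\to R$ be smooth, projective and equivariant, with $\det T_\pi$ relatively ample. For points $p'$ above points $p$ over $\Omega$,
$$
\log|p'|\ll\log|p|+\max(0,\deg T_\pi(p')).
$$
\end{enumerate}
\end{lem}

\begin{proof}
Very ample equivariant line bundles exist, and give equivariant embeddings in projective space \cite{Sumihiro}. For such a bundle, $\deg L(p)$ differs from the logarithmic Weil height of $y$ by $O(\log2\|h\|)$. Every equivariant line bundle is a ratio of two such bundles, which proves (1). For (2) apply the same remark to a very ample bundle of the form $(\det T_\pi)^m\otimes\pi^*L$.
\end{proof}

\subsection{Weights}
Let $N(p)\subset T^*_R(p)$ be the subspace of covectors vanishing on the tangent space of the orbit $\sH y$. We define
$$
w(p)=e^{\deg T_R(p)}\,\theta(N(p)),\qquad \mass(\cS)=\int_\cS\frac{d\mu}{w}.
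$$
If $\sH$ is trivial and $R=X$ is projective, the points over $X(\A)$ are the rational points, and $\mass(\cS(X,X(\A),2B))$ is the sum in \eqref{eqn:weighted}.

\subsection{Torsors}
Let $1\to\sU\to\sH'\to\sH\to1$ be an exact sequence of groups as above, with $\sU$ unipotent or $\sH$ trivial. Let $R'\to R$ be an equivariant $\sU$-torsor which is Zariski locally trivial.

\begin{lem}\label{lem:torsor}
Given $\Omega$, there are a bounded set $\Omega'$ and a constant $C$ with the following property. For measurable $\cS\subset\cS(R,\Omega,B)$, the set $\cS'$ of points of $\cS(R',\Omega',B^C)$ above $\cS$ satisfies $\mass(\cS)\ll\mass(\cS')$.
\end{lem}

\begin{proof}
Since $\sH'$ has no characters, $\det T_{R'}$ is the pullback of $\det T_R$. The conormal spaces of orbits also correspond. Hence $w(p')\asymp w(p)$ for $p'$ above $p$.

Take sections $\sigma_\al$ over a finite affine cover $R=\bigcup R_\al$. Cover $\Omega_v$ by compact sets $\Omega_{v,\al}\subset R_\al(F_v)$, equal to $R_\al(\cO_v)$ for almost all $v$. Given $(y,h)$ with $y\in R_\beta$, put $y'=\sigma_\beta(y)$. For each $v$ choose $\al$ with $h_vy\in\Omega_{v,\al}$, and let $h'_v$ be the lift of $h_v$ with $h_v'y'=\sigma_\al(h_vy)$. This lift is a fixed polynomial in the affine coordinates of $h_v$, $y$ and $h_vy$. So $(y',h')$ has polynomial size and lies over a fixed bounded set.

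The same holds for $(y',uh')$ with $u$ in a fixed compact neighborhood of $1$ in $\sU(\A)$. Since $\sU(F)$ acts simply transitively on the rational points above $y$, the measure on the fiber over $(y,h)$ is the Haar measure in $u$. The lemma follows.
\end{proof}

\section{The height integral of an orbit}\label{sect:orbits}

The next computation is modeled on the height integrals of \cite{STT}, but the closure of the orbit may be singular.

\begin{prop}\label{prop:orbit}
Let $O=\sH y_0\subset R$ be the orbit of a rational point with connected stabilizer $\sA$. Assume that $\sH\to O$ is Zariski locally trivial. Then the points $(y,h)\in\cS(R,\Omega,B)$ with $y\in O(F)$ have mass $O(B^\eps)$, for every $\eps>0$.
\end{prop}

\begin{proof}
{\em Unfolding.} Using local sections, we see that each of these points has a representative $(y_0,g)$ with $\|g\|\le B^C$, and $g$ is well defined in $\sH(\A)/\sA(F)$. Give $T_O$ the norms induced from $T_R$, and fix $0\ne e\in\det T_{y_0}O$. The space $N(p)$ is dual to $T_R(p)/T_O(p)$, so Lemma~\ref{lem:basic}(3) gives
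$$
w(p)^{-1}\ll e^{-\deg T_O(p)}=\prod_v\|g_ve\|_v .
$$
Let $\mu_v$ be the measure on $O(F_v)\cap\Omega_v$ defined by the norm on $\det T_O$. Choose left invariant gauge forms on $\sH$ and $\sA$ compatible with $e$. Then $\|g_ve\|_v\,dg_v$ is the product of $\mu_v$ and the left Haar measure on the fibers $g_v\sA(F_v)$. Let $\lambda_v=\vol\,\sA(\cO_v)$ for almost all $v$, and $\lambda_v=1$ otherwise. We divide the local measures on $\sA$ by $\lambda_v$, and use $\prod_v\lambda_v\mu_v$ on $O(\A)$.

\smallskip
{\em Truncation.} Two elements of norm at most $B^C$ in one fiber differ by some $a\in\sA(\A)$ with $\log|\chi(a)|_\A=O(\log B)$, for $\chi$ in a basis of the $F$-characters of $\sA$. The quotient $\sA(\A)^1/\sA(F)$ has finite volume \cite{Borel}. So each fiber contributes $O((\log B)^C)$.

Embed $R$ equivariantly in projective space. Let $f_1,\dots,f_l$ be integral forms of one degree which span an $\sH$-stable space and cut out $\partial O=\bar O\setminus O$ on the closure $\bar O$. For finite $v$ put $\delta_v(u)=\max_i|f_i(u)|_v\le1$, using primitive coordinates, and for infinite $v$ put $\delta_v=1$. By stability of the span, $\prod_v\delta_v(g_vy_0)\gg\|g\|^{-C}$. The mass is therefore
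\begin{equation}\label{eqn:euler}
\ll B^{C\eps}(\log B)^C\prod_v\lambda_v\int_{O(F_v)\cap\Omega_v}\delta_v^\eps\,d\mu_v ,
\end{equation}
with $C$ independent of $\eps$.

\smallskip
{\em Local integrals.} Let $d=\dim O$. Over $\Omega$ we may use the norms induced from projective space. In the unit polydisc of an affine chart, $\mu_v$ is bounded by a constant times the sum of the measures $|\varpi^*dx|_v$, where $\varpi$ runs over the coordinate projections to $d$-space. Each fiber of $\varpi$ has at most $\deg\bar O$ unramified points. Thus the measure of a set is bounded by a constant times the total measure of its projections. In particular all factors in \eqref{eqn:euler} are finite.

For almost all $v$, a point with $\delta_v<1$ reduces to one of the $O(q_v^{d-1})$ points of $\partial O$ modulo $v$. Such points have measure $O(q_v^{-1})$, and $\delta_v\le q_v^{-1}$ on them. The points with $\delta_v=1$ lie in $O(\cO_v)=\sH(\cO_v)/\sA(\cO_v)$. Since $\lambda_v\ll1$, the factor at $v$ is at most
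$$
\vol\,\sH(\cO_v)+O(q_v^{-1-\eps})=1+O(q_v^{-2})+O(q_v^{-1-\eps}).
$$
The product converges.
\end{proof}

\part{Bundles on the projective line}

\section{Geometry}\label{sect:geometry}

\subsection{Parahoric bundles}\label{sect:parahoric}
Fix a split maximal torus and a Borel subgroup $\sT\subset\sB\subset\G$. We use the root system of $\G^n$, one factor for each marked point. Put $\fa=X_*(\sT^n)\otimes\R$, with a Euclidean norm invariant under the Weyl group $W$ of $\G^n$. Let $I$ be the set of nodes of the $n$ affine Dynkin diagrams and $I_0$ the set of finite nodes. For $i\in I$, let $\al_i$ be the gradient of the corresponding affine root and $s_i\in W$ its reflection. For $i\notin I_0$ the root $\al_i$ is the negative of a highest root.

A {\em type} is a subset $\tau\subset I$ omitting at least one node of each diagram. It defines a Bruhat--Tits group scheme on $\PP^1$ with connected fibers, equal to $\G$ away from the $t_j$. The stack $\Bun_\tau$ of its torsors is smooth and locally of finite type \cite{Heinloth}. The cotangent space at $\cE$ is the space $H^0(\PP^1,\ad(\cE)^*\otimes\Omega^1)$ of Higgs fields.

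For $\tau=I_0$ we get the stack $\Bun_\G$ of $\G$-bundles. For $\tau=\emptyset$ we get the stack $\Bun_\Iw$ of $\G$-bundles with $\sB$-reductions at the $t_j$. The latter carries a $\sT^n$-torsor, and we write $L_\chi$ for the line bundle associated with the character $-\chi$.

The map $\Bun_\Iw\to\Bun_\tau$ is the bundle of full flag varieties of a reductive group with simple roots $\al_i$, $i\in\tau$. Its relative tangent bundle is an iterated extension of the $L_\beta$, where $\beta$ runs over the positive roots of this group. For $\tau=\{i\}$ the fibers are projective lines, which we call {\em $i$-lines}. Their tangent bundle is $L_{\al_i}$, and $L_\chi$ descends to $\Bun_{\{i\}}$ when $\langle\chi,\al_i^\vee\rangle=0$.

\subsection{Charts}\label{sect:charts}
Let $z=1/t$ and $\sH=\G(F[z]/z^N)$, regarded as an algebraic group over $F$. It is the semidirect product of $\G$ and a unipotent group $\sH_1$, and has no characters. A {\em framing} of a bundle is a trivialization over ${\rm Spec}\,F[z]/z^N$.

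Let $\mathcal U\subset\Bun_\G$ be open and quasi-compact. It is well known that for large $N$ the framed bundles in $\mathcal U$ form a smooth quasi-projective variety $R_0$. Indeed, a framed vector bundle in a bounded family is determined by the jets at $\infty$ of the sections of a fixed twist, that is, by a point of a Grassmannian, and the reductions to $\G$ form an affine scheme. Let $\pi:R\to R_0$ be the bundle of $\sB$-reductions at the $t_j$. We call $R$ a {\em chart}. The stack $[R/\sH]$ is open in $\Bun_\Iw$. Framings are carried along all $i$-lines, since $\infty$ is not a marked point.

Over any extension of $F$, a $\G$-bundle on $\PP^1$ which is trivial at $\infty$ is induced from $\cO(1)$ by a dominant cocharacter, and its automorphism group is connected \cite{Gille}, \cite{Ramanathan}. So $R_0$ is a finite union of orbits of rational points with connected stabilizers. Each orbit map is surjective on points over every field. It therefore has a rational section, and by translation it is Zariski locally trivial. Proposition~\ref{prop:orbit} gives
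\begin{equation}\label{eqn:anchor}
\mass(\cS(R_0,\Omega,B))\ll B^\eps .
\end{equation}

\subsection{Very stable bundles}
The following is a form of Laumon's theorem on the nilpotent cone \cite{Laumon}.

\begin{lem}\label{lem:verystable}
In a split moduli space $X$ the very stable bundles form a dense open subset $U$, and $\Theta(x)\ll1$ for $x\in U(F)$.
\end{lem}

\begin{proof}
Evaluate a Higgs field at an unmarked rational point and apply a homogeneous invariant polynomial of positive degree. This gives a regular function on $T^*X$, homogeneous along the fibers. Finitely many such functions $f$ cut out the nilpotent Higgs fields. In particular $U$ is open.

If $c>0$ is small and $\Phi\in T_x^*X$ is $c$-small, then $\prod_v|f(\Phi)|_v<1$ for each of these $f$. Hence $\Phi$ is nilpotent, and $\Phi=0$ if $x\in U(F)$. Now Lemma~\ref{lem:basic}(1) gives $\Theta(x)\ll1$.

It remains to show that $U$ contains the generic point. Let $K$ be an algebraic closure of $F(X)$, let $\cE$ be the corresponding bundle on $\PP^1_K$, and let $\Phi$ be a nilpotent Higgs field. By Steinberg's theorem $\cE$ is trivial over $K(t)$. We may choose the trivialization so that $\Phi$ annihilates ${\rm Lie}\,\sB$. The bundle is then described by elements $g_c\in\G(K((s_c)))$, where $s_c$ is a local parameter at $c\in\PP^1(K)$. By the Iwasawa decomposition we may take $g_c=b_c\dot w_c$, with $b_c\in\sB(K((s_c)))$ and $\dot w_c\in\G(F)$.

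The Kodaira--Spencer class of a derivation $\partial$ of $K/F$ is represented by the elements $(\partial g_c)g_c^{-1}$, which lie in ${\rm Lie}\,\sB$. Its residue pairing with $\Phi$ vanishes. Since $X$ is open in $\Bun_\tau$, these classes fill $H^1(\ad(\cE))$. By Serre duality $\Phi=0$.
\end{proof}

\section{Reduction}\label{sect:reduction}

\subsection{Billiards}
Call a word $i_1,\dots,i_l$ {\em legal} for $a\in\fa$ if
$$
\al_{i_m}(s_{i_{m-1}}\cdots s_{i_1}a)\ge0,\qquad m=1,\dots,l .
$$
Its {\em result} is $s_{i_l}\cdots s_{i_1}a$.

\begin{lem}\label{lem:billiard}
There is a constant $K$ such that every $a\in\fa$ has a legal word in $I$ with dominant result, and a legal word in $I_0$ with antidominant result, both of length at most $K$.
\end{lem}

\begin{proof}
A word which works for one regular $a$ works on its closed Weyl chamber. So we may assume that rays with direction $a$ are dense in the quotient of $\fa$ by the coroot lattice.

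Start from a general point of the fundamental alcove with velocity $-a$, and reflect in the walls. A trajectory with velocity $-a'$ can hit the wall $i$ only if $\al_i(a')>0$, and it leaves with velocity $-s_ia'$. So the walls hit form a legal word. The unfolded trajectory is dense modulo the coroot lattice, and meets every alcove modulo translations. Hence every element of $-Wa$ occurs as a velocity. This proves the first claim. For the second, take a reduced word for the element of $W$ which makes $a$ antidominant.
\end{proof}

\subsection{One move}
For a point $p$ of a chart $R$ define $a(p)\in\fa$ by
$$
\chi(a(p))=\deg L_\chi(p)
$$
for $\chi$ in a basis of the characters of $\sT^n$. For any other fixed $\chi$ this holds up to $O(1)$. Besides $w$ we use the weight
$$
w'(p)=w(\pi(p))\cdot e^{\deg T_\pi(p)}\,\theta(T_\pi^*(p)).
$$
By Lemma~\ref{lem:basic}(3),
\begin{equation}\label{eqn:wprime}
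w'(p)\gg w(\pi(p)).
\end{equation}

Fix $i\in I$. Let $R^\circ\subset R$ be an $\sH$-stable open set such that the $i$-lines through its points lie in $R$, and let $\Omega\subset R^\circ(\A)$ be bounded. For $p=(y,h)$ over $\Omega$, an {\em $i$-neighbor} is a point $p'=(y',h)$ with $y'$ on the $i$-line through $y$. Neighbors lie over a larger bounded set, by properness. Put $b=\al_i(a(p))$ and $b'=\al_i(a(p'))$.

\begin{lem}\label{lem:move}
\begin{enumerate}
\item $a(p')=a(p)+\frac12(b'-b)\al_i^\vee+O(1)$.
\item There are $O(1+e^T)$ neighbors with $b'\le T$.
\item If $b\ge0$, there is a neighbor with $-b-C\le b'\le C$. Any such neighbor has size at most $|p|^C$. We call it an {\em $i$-reduction} of $p$.
\item An $i$-reduction satisfies $w(p)\gg e^bw(p')$. If $i\in I_0$, it also satisfies $w'(p)\gg e^bw'(p')$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Z$ be the variety of pairs $(y,y')$ on a common $i$-line, with $y\in R^\circ$. If $\langle\chi,\al_i^\vee\rangle=0$, the two pullbacks of $L_\chi$ to $Z$ are equivariantly isomorphic. This gives (1).

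The map $Z\to R^\circ$ has the diagonal section, so it is the bundle of lines in an equivariant vector bundle $E$ of rank two. The neighbors of $p$ are the lines $\ell\subset E(p)$, and $b'=b(\ell)+O(1)$. Now (2) and (3) follow from Lemmas~\ref{lem:plane} and~\ref{lem:size}.

The bundle $\bar T=T_R/L_{\al_i}$, together with the map to it from ${\rm Lie}\,\sH$, is pulled back from the stack of framed bundles of type $\{i\}$. Put $\bar N=N\cap\bar T^*$ and $\bar w=e^{\deg\bar T}\theta(\bar N)$. Then $\bar w(p)\asymp\bar w(p')$. The quotient $N/\bar N$ maps injectively to $L_{\al_i}^*$, with bounded norms. Lemma~\ref{lem:basic} gives
$$
w(p)\gg e^b\,\bar w(p),\qquad w(p')\ll e^{b'}(1+e^{-b'})\,\bar w(p')\ll\bar w(p').
$$
This proves (4) for $w$. For $i\in I_0$ we have $\pi(p)=\pi(p')$, and the same argument applies to $T_\pi/L_{\al_i}$.
\end{proof}

\subsection{Many moves}
We treat two cases together. In the {\em affine case} the moves are indexed by $I$, the weight is $\omega=w$, and $\mathsf C$ is the dominant chamber. In the {\em finite case} the moves are indexed by $I_0$, the weight is $\omega=w'$, and $\mathsf C$ is the antidominant chamber.

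\begin{prop}\label{prop:game}
Let $C_0,\delta>0$. There is an integer $k$, depending only on $\G,n,C_0,\delta$, with the following property. Let $R^\circ$ be an $\sH$-stable open subset of a chart $R$, such that any $k$ moves starting in $R^\circ$ stay in $R$. Fix a bounded set in $R^\circ(\A)$, and let $B$ be large. For $h\in\sH(\A)$, let $\cS$ be a set of pairs $p=(y,h)$ over this bounded set with $|a(p)|\le C_0\log B$.

Then there is a set $\cS'$ of pairs, each obtained from an element of $\cS$ by at most $k$ reductions, such that
$$
|a(p')|\le2C_0\log B,\qquad{\rm dist}(a(p'),\mathsf C)\le\delta\log B
$$
for $p'\in\cS'$, and, uniformly in $h$ and $\cS$,
$$
\sum_{p\in\cS}\omega(p)^{-1}\ll(\log B)^k\sum_{p'\in\cS'}\omega(p')^{-1}.
$$
\end{prop}

\begin{proof}
We move a point in rounds. Let $p_0$ be the point at the start of a round. Take the word $i_1,\dots,i_l$ which Lemma~\ref{lem:billiard} provides for $a_0=a(p_0)$, and put $a_m=s_{i_m}a_{m-1}$, so that $a_l\in\mathsf C$. Let $p_m$ be an $i_m$-reduction of $p_{m-1}$ if $\al_{i_m}(a(p_{m-1}))\ge0$, and $p_m=p_{m-1}$ otherwise. Put $e_m=|a(p_m)-a_m|$. Below, $c_1,c_2,\dots$ are positive and depend only on the root system.

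If step $m$ is skipped, then $0\le\al_{i_m}(a_{m-1})\le c_1e_{m-1}$, so $e_m\le c_2e_{m-1}$. If it is carried out, with $i=i_m$, then Lemma~\ref{lem:move}(1) gives
\begin{align*}
a(p_m)&=s_ia(p_{m-1})+\tfrac12(b+b')\al_i^\vee+O(1),\\
|a(p_m)|^2&=|a(p_{m-1})|^2-\tfrac14|\al_i^\vee|^2(b^2-b'^2)+O(1+|a(p_{m-1})|).
\end{align*}
Since $|b'|\le b+C$, a step increases $|a|$ by at most $O(1)$.

Fix $\delta_1>0$. Suppose that every step carried out in the round has $b+b'\le\delta_1\log B$. As $b+b'\ge-C$, we get $e_l\le c_3\delta_1\log B+O(1)$. We choose $\delta_1=\delta/2c_3$. Then $a(p_l)$ is within $\delta\log B$ of $\mathsf C$, and we stop.

Otherwise some step has $b+b'>\delta_1\log B$. It also has $b-b'>\delta_1\log B-2C$, because $b'\le C$. So the round lowers $|a|^2$ by at least $c_4\delta^2(\log B)^2$, and we start a new round. This can happen at most $C_0^2/c_4\delta^2$ times. We may therefore take $k=K(1+\lceil C_0^2/c_4\delta^2\rceil)$. The terms $O(1)$ depend on $k$ and on the chart, but they only affect how large $B$ must be.

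Let $\cS'$ be the set of end points. Fix $i$ and $p'$, and consider the points $p$ with $0\le b\ll\log B$ of which $p'$ is an $i$-reduction. By Lemma~\ref{lem:move}(2), $O(e^m)$ of them have $m\le b<m+1$. By Lemma~\ref{lem:move}(4), each of these has $\omega(p)\gg e^m\omega(p')$. Thus
$$
\sum_p\omega(p)^{-1}\ll(\log B)\,\omega(p')^{-1}.
$$
Apply this at most $k$ times, and sum over the boundedly many sequences of indices.
\end{proof}

\subsection{The mass inequality}

\begin{thm}\label{thm:mass}
For every chart $R$, every bounded set $\Omega$ and every $\eps>0$,
$$
\mass(\cS(R,\Omega,B))\ll B^\eps .
$$
\end{thm}

\begin{proof}
By Lemma~\ref{lem:size} there is $C_0$ such that these points satisfy $|a(p)|\le\frac12C_0\log B$. Fix $\delta>0$ and take $k$ from the affine case of Proposition~\ref{prop:game}. The bundles reached from $\mathcal U$ in $k$ moves lie in a quasi-compact open set $\mathcal U'$. Increase $N$ so that $\mathcal U'$ defines a chart, and lift the points by Lemma~\ref{lem:torsor}. This changes $a(p)$ by $O(1)$ and sizes polynomially. We keep the names $R$ and $\sH$ for the new chart and group.

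Fix $h$, and let $\cS$ be the set of lifted pairs $(y,h)$. The affine case of Proposition~\ref{prop:game} replaces $\cS$ by a set $\cS'$ on which $\beta(a(p))\ge-c\delta\log B$ for all positive roots $\beta$. Here and below $c$ depends only on $F$, $\G$ and $n$. On $\cS'$ we have
$$
\theta(T_\pi^*(p))\ll\prod_{\beta>0}(1+e^{-\beta(a(p))})\ll B^{c\delta}.
$$
Since $N(\pi(p))\subset N(p)$, it follows that
$$
w(p)\gg w(\pi(p))\,e^{\deg T_\pi(p)}\gg B^{-c\delta}w'(p).
$$
Now apply the finite case of Proposition~\ref{prop:game} to $\cS'$; these moves do not leave $R$. We obtain a set $\cS''$ on which $\beta(a(p))\le c\delta\log B$ for all positive $\beta$.

A point $p\in\cS''$ above a given point $\bar p$ of $R_0$ is determined by a Borel subalgebra $\mathfrak b$ of the adelic space $\bigoplus_j\ad(\cE)_{t_j}$ attached to $\bar p$. Up to $O(1)$, the graded pieces of $\mathfrak b$ have degrees $0$ and $-\beta(a(p))$, and those of the quotient have degrees $\beta(a(p))$. By Lemma~\ref{lem:subspaces} there are $O(B^{c\delta})$ such $p$. With \eqref{eqn:wprime} we get
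$$
\sum_{p\in\cS}w(p)^{-1}\ll B^{c\delta}(\log B)^{C}\sum_{\bar p}w(\bar p)^{-1}.
$$
Here $\bar p=(\bar y,h)$ runs over points of $R_0$ of size at most $B^C$ over a fixed bounded set. Integrate over $h$, and apply \eqref{eqn:anchor} with exponent $\delta/C$. The mass is $O(B^{(c+2)\delta})$, and $\delta$ was arbitrary.
\end{proof}

\section{Construction of rational points}\label{sect:lower}

In this section we prove Theorem~\ref{thm:main}(2). Let $X_\Iw\subset\Bun_\Iw$ be the preimage of $X$. The normalizer of the Iwahori subgroup at $t_1$ permutes the components of $\Bun_\Iw$ transitively, and permutes the types. So we may assume that $X_\Iw$ lies over the component of the trivial bundle.

\subsection{Bundles which jump at one prime}\label{sect:jump}
Take a chart in this component which contains a nontrivial bundle. The trivial bundles form the open orbit $O=\sH_1y_0\cong\sH_1$, where $y_0$ has stabilizer $\G$. Since $O$ is affine, its complement contains an orbit $D$ of codimension one. We shrink the chart to $R_0=O\cup D$.

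Let $e$ be the exterior product of the vector fields given by a basis of ${\rm Lie}\,\sH_1$. It is an $\sH$-invariant section of $\det T_{R_0}$. It has no zero on $O$, and vanishes to some order $\kappa\ge1$ along $D$, because the vector fields are tangent to $D$. Put $Q=B^{1/\kappa}$.

For a prime $\fp$ of norm $q\in(Q,2Q]$, consider those $u\in\sH_1(\A)$ for which $u_\fp y_0$ is an integral point of $R_0$ meeting $D$ with multiplicity one, and whose other components lie in a fixed bounded neighborhood of $1$. By the Lang--Weil estimate, the points in question have measure $\gg q^{-1}$ in $R_0(\cO_\fp)$. The Haar measure of $\sH_1$ has density $\|e\|_\fp^{-1}=q^\kappa$ on them. Summing over $\fp$, we obtain a set of $u$ of volume $\gg B/\log B$. For these $u$ and all $a\in\G(\A)/\G(F)$, the point $\bar p=(y_0,ua)$ lies over a fixed bounded set, and
\begin{equation}\label{eqn:degree}
\deg T_{R_0}(\bar p)=\log B+O(1).
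\end{equation}

\subsection{Frames}
Let $\cP\to R_0$ be the right $\G^n$-torsor of trivializations at $t_1,\dots,t_n$, and put $Y=(\G/\sB)^n$. Then $R=\cP\times^{\G^n}Y$. A global trivialization gives $\sigma_0\in\cP(F)$ above $y_0$, with $a\sigma_0=\sigma_0(a,\dots,a)$ for $a\in\G$.

For $u$ as above, the theorems of Lang and Hensel give $k=(k_j)\in\G(F_\fp)^n$ with $u_\fp\sigma_0k\in\cP(\cO_\fp)$. The entries of $k$ are values of fixed rational functions on $\cP$ with poles only above $D$. Hence $\|k\|\le B^C$.

Choose a compact set $\mathcal K\subset\G(\A)$ whose image in $\G(\A)/\G(F)$ has probability greater than $1-1/(2n+2)$. By invariance of the measure, at least half of the classes $a$ have a representative in $\mathcal K$ and admit $\gamma_j\in\G(F)$ with $k_j^{-1}a\gamma_j\in\mathcal K$ for all $j$. We keep only these classes, and put
$$
g=ua,\qquad\sigma=\sigma_0(\gamma_1,\dots,\gamma_n)\in\cP(F).
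$$
Then $g\sigma$ lies in a fixed bounded subset of $\cP(\A)$, and the $\gamma_j$ have height at most $B^C$. Away from $\fp$ and a fixed finite set of places, $g$ and $\sigma$ are integral. The points $(y_0,g)$ which we have kept have measure $\gg B/\log B$.

\subsection{Flags}
Let $Z\subset R$ be the closed set of framed bundles not in $X_\Iw$. It is $\sH$-stable, of codimension at least two. So it has codimension at least two in the fibers over $O$, and contains no fiber over $D$.

\begin{lem}\label{lem:flags}
For each $(g,\sigma)$ as above there is $\eta\in Y(F)$ of height $O(B^{C\eps})$ such that $g\sigma\eta$ lies in a fixed bounded subset of $(R\setminus Z)(\A)$ and $\sigma\eta$ maps to $U$. The constant $C$ is independent of $\eps$.
\end{lem}

\begin{proof}
For $\gamma\in\G(\Z)^n$ put $Z_\gamma=\{(\sigma',\xi)\in\cP\times Y\mid\sigma'\gamma\xi\in Z\}$. The group $\G(\Z)^n$ is Zariski dense and $Z$ contains no fiber. So we can choose a sequence of elements $\gamma$ such that each $Z_\gamma$ contains no irreducible component of any intersection of the preceding ones. Then any $\nu=1+\dim(\cP\times Y)$ of these sets have empty intersection.

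Let $\Xi$ consist of the first $M$ elements of the sequence. Let $\xi$ run over the big cell of $Y$, an affine space over $\Z$. For $v$ outside a fixed finite set, let $Z_v$ be the set of $\xi$ modulo $v$ such that $g_v\sigma\gamma\xi$ reduces into $Z$ for some $\gamma\in\Xi$. It is a proper closed subset, defined by equations of degree at most $d=O(M)$.

Let $S$ consist of the fixed exceptional places, including the infinite ones, and the places above primes up to $2d[F:\Q]$. Then $\#S=o(M)$, and we fix $M$ with $\nu\,\#S<M$.

For $v\notin S\cup\{\fp\}$ the element $g_v$ is integral. So $Z_v$ is given by reducing the equations of
$$
\{\xi\mid\sigma\gamma\xi\in Z\text{ for some }\gamma\in\Xi\}.
$$
This set has codimension at least two, and its equations have height $B^{O(1)}$. We clear denominators and multiply them by $q$, so that they vanish on $Z_\fp$ as well. Apply Lemma~\ref{lem:sieve}, with no conditions at $S$. We get an integral $\xi$ with $|\xi|\le B^\eps$ which avoids $Z_v$ for all $v\notin S$, and such that $\sigma\gamma\xi$ maps to $U$ for all $\gamma\in\Xi$.

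For $v\in S$ the pair $(g_v\sigma,\xi)$ lies in a fixed compact set. In that set the $Z_\gamma(F_v)$ have open neighborhoods any $\nu$ of which have empty intersection. Since $\nu\,\#S<M$, there is $\gamma\in\Xi$ such that $(g_v\sigma,\xi)$ avoids the neighborhood of $Z_\gamma(F_v)$ for every $v\in S$. Take $\eta=\gamma\xi$.
\end{proof}

\subsection{Counting}
The points $p=(\sigma\eta,g)$ have measure $\gg B/\log B$. The pullback of $L_\chi$ to $\cP\times Y$ comes from $Y$, so
\begin{equation}\label{eqn:smalla}
|a(p)|\le C\eps\log B+O(1).
\end{equation}
Let $y\in X_\Iw(F)$ and $x\in U(F)$ be the images of $p$. By Lemma~\ref{lem:flags}, $p$ lies over a bounded set in the $\sH$-torsor of framings over $X_\Iw$. Degrees computed at $p$ therefore agree, up to $O(1)$, with logarithmic heights on $X_\Iw$. The relative tangent bundles of $R\to R_0$ and $X_\Iw\to X$ are iterated extensions of bundles $L_\beta$. Hence \eqref{eqn:degree} and \eqref{eqn:smalla} give
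$$
H_{-K_X}(x)\ll B^{1+C\eps}.
$$
The points $p$ with a given $y$ have bounded measure, since $\sH(\A)$ acts properly on the adelic points of a torsor. By Lemma~\ref{lem:subspaces}, applied to Borel subalgebras as in the proof of Theorem~\ref{thm:mass}, each $x$ has $O(B^{C\eps})$ preimages $y$ satisfying \eqref{eqn:smalla}. We have found $\gg B^{1-C\eps}/\log B$ points of $U(F)$ of height $O(B^{1+C\eps})$, with $C$ independent of $\eps$. This proves Theorem~\ref{thm:main}(2).

\section{Examples}\label{sect:examples}

\subsection{Parabolic bundles}
Let $\G={\rm PGL}_r$. Fix a degree, flag types at the $t_j$, and weights for which semistability implies stability. The moduli space $X$ of stable parabolic bundles, when nonempty, is smooth, projective and geometrically connected. Since ${\rm Pic}^0(\PP^1)=0$, it is an open substack of the corresponding $\Bun_\tau$. Suppose that the rank, the degree and the dimensions in the flags have no common factor. Then there is a universal vector bundle \cite{BY}, so $X$ is a split moduli space.

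\subsection{Linear spaces on two quadrics}
Let $n=2g+1$, $r=n-2k\ge3$ and $\G={\rm SO}_r$. At $t_j$ we take the connected stabilizer of the lattice whose form is the sum of $\langle t-t_j\rangle$ and a split unimodular form of rank $r-1$. This defines a type $\tau$.

An object of $\Bun_\tau$ is then given, up to similarity and locally on the base, by the following data. There is a bundle $V$ of rank $r$ with a quadratic form $V\to\cO(1)$ whose discriminant divisor is $\sum_jt_j$. For each $j$ there is a {\em ruling}, that is, a choice of one of the two families of maximal isotropic subspaces in the nondegenerate quotient of $V_{t_j}$. The discriminant condition gives $\deg V=-k$.

\begin{prop}\label{prop:quadrics}
The variety $X_k$ is a split moduli space in $\Bun_\tau$. Its complement in its component has codimension at least two, and $-K_{X_k}=\cO(2g-2k-1)$ in the Pl\"ucker embedding.
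\end{prop}

\begin{proof}
Let $\mathcal M\subset\Bun_\tau$ be the open substack where $H^0(V(-1))=0$. On it, $H^1(V(-1))$ has dimension $k$. Let $\La$ be its dual, and consider the quadratic bundle
$$
(\La\otimes\cO)\oplus V\oplus\La^*(1).
$$
The isometries which preserve the flag $\La\subset\La\oplus V$ and act trivially on its graded pieces form an extension of $\La\otimes V(-1)$ by $(\wedge^2\La)(-1)$. The latter bundle has no cohomology. So torsors under this group have no automorphisms, and are classified by $\La\otimes H^1(V(-1))={\rm End}(\La)$.

Twisting by the identity of $\La$ gives a quadratic bundle $\cV$ of rank $n$, with an isotropic subbundle $\La\otimes\cO$ such that $\La^\perp/\La=V$. By construction $\cV(-1)$ has no cohomology, so $\cV$ is a trivial bundle with a pencil of quadratic forms. Its discriminant divisor is $\sum_jt_j$, and its rulings correspond to those of $V$.

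Conversely, take such a pencil and a common isotropic subspace $\La$ of dimension $k$. The kernel of a singular member is not isotropic for the pencil, so $\cV\to\La^*(1)$ is surjective. For $V=\La^\perp/\La$, the sequence
$$
0\to V\to\cV/\La\to\La^*(1)\to0
$$
shows that $H^0(V(-1))=0$ and $\La^*\cong H^1(V(-1))$. These constructions are mutually inverse and work in families.

Locally in the \'etale topology, such a pencil is isometric to $\sum_jc_j(t-t_j)x_j^2$. Its isometries modulo $\pm1$ form the group $\{\pm1\}^n/\pm1$. The element $(\varepsilon_i)$ changes the $j$th ruling by $\prod_{i\ne j}\varepsilon_i$, so the group acts freely on the $2^n$ choices of rulings, with two orbits.

The vectors $(\varphi(t_j))_j$, for polynomials $\varphi$ of degree less than $g$, form a $g$-dimensional subspace on which \eqref{eqn:quadrics} holds. This subspace selects rulings over $F$. Hence $\mathcal M$ is the disjoint union of two copies of $X_k$. The same subspace shows that the form at $\infty$ and the nondegenerate quotients at the $t_j$ are split. The torsors under the reductive quotients at these points are thus pulled back from Levi torsors over isotropic Grassmannians of split groups. They are Zariski locally trivial, and unipotent radicals do not affect this.

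If $V\notin\mathcal M$, then $V$ has a subbundle $\ell\cong\cO(m)$ with $m\ge1$. It is isotropic for reasons of degree. It does not meet the kernels at the $t_j$, since the form degenerates there only to first order. The bundle $V'=\ell^\perp/\ell$ has rank $r-2$ and degree $-k-1$. The stack of pairs $(V,\ell)$ is smooth of dimension $\dim\Bun_\tau+\chi(V'(-m))$, and
$$
-\chi(V'(-m))=k+1+(m-1)(r-2)\ge2 .
$$
So the complement of $\mathcal M$ has codimension at least two. As $\Bun_\tau$ has two geometric components, $X_k$ is geometrically connected and is the part of $\mathcal M$ in one of them.

Finally, $\dim\Bun_\tau=(n-r)(r-1)/2=2k(g-k)$. This is the expected dimension of $X_k$ as the zero locus of two sections of ${\rm Sym}^2\La^*$ on the Grassmannian. Adjunction gives $-K_{X_k}=\cO(n-2k-2)$.
\end{proof}

\section{The Batyrev--Manin conjecture}\label{sect:BM}

\begin{thm}\label{thm:weighted}
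The inequality \eqref{eqn:weighted} holds for every split moduli space $X$.
\end{thm}

\begin{proof}
The framings over $X_\Iw$ form a Zariski locally trivial $\sH$-torsor, which is open in a chart. By Lemma~\ref{lem:torsor} and Theorem~\ref{thm:mass}, the inequality holds for $X_\Iw$.

Let $\rho:X_\Iw\to X$ be the projection. Its fiber over $x\in X(F)$ has rational points, because $X$ is split. Choose one, $y$, which minimizes the ample height $\deg T_\rho(y)$. Along an $i$-line with $i\in\tau$ this height changes by $b'-b+O(1)$. By Lemma~\ref{lem:plane}, minimality forces $\deg L_{\al_i}(y)\le C$ for all $i\in\tau$. So every graded piece $L_\beta$ of $T_\rho$ has degree $b_\beta\le C$ at $y$. By Lemma~\ref{lem:size} the height of $y$ is polynomial in that of $x$, and by Lemma~\ref{lem:basic}
$$
w(y)\ll w(x)\prod_\beta e^{b_\beta}(1+e^{-b_\beta})\ll w(x).
$$
The inequality for $X$ follows from that for $X_\Iw$.
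\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:quadrics}]
Let $U$ be the very stable locus. By Lemma~\ref{lem:verystable} and Theorem~\ref{thm:weighted},
$$
\sum_{x\in U(F),\ H(x)\le B}H_{-K_X}(x)^{-1}\ll B^\eps .
$$
If $-K_X$ is ample, this gives $\cN(U,-K_X,B)\ll B^{1+\eps}$.

Let $L$ be big. The variety $X$ is dominated by $(\G/\sB)^n$, so $a(L)>0$. For a rational number $a>a(L)$ the class $aL+K_X$ is big. On a smaller dense open set we therefore have $H_{-K_X}\ll H_L^a$ and $H\ll H_L^C$. The number of its points with $H_L\le B$ is $O(B^{a+\eps})$. This proves part (1) of Theorem~\ref{thm:main}. Part (2) was proved in Section~\ref{sect:lower}.

Theorem~\ref{thm:quadrics} follows from both parts and Proposition~\ref{prop:quadrics}, for every dense open subset of the very stable locus.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BM} V. Batyrev and Yu. Manin, Sur le nombre des points rationnels de hauteur born\'ee des vari\'et\'es alg\'ebriques, {\em Math. Ann.} 286 (1990).

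\bibitem{Bhargava} M. Bhargava, The density of discriminants of quartic rings and fields, {\em Ann. of Math.} 162 (2005).

\bibitem{Bhosle} U. Bhosle, Moduli of orthogonal and spin bundles over hyperelliptic curves, {\em Compositio Math.} 51 (1984).

\bibitem{BY} H. Boden and K. Yokogawa, Rationality of moduli spaces of parabolic bundles, {\em J. London Math. Soc.} 59 (1999).

\bibitem{Borel} A. Borel, Some finiteness properties of adele groups over number fields, {\em Publ. Math. IH\'ES} 16 (1963).

\bibitem{Brandes} J. Brandes, Forms representing forms and linear spaces on hypersurfaces, {\em Proc. London Math. Soc.} 108 (2014).

\bibitem{BSJ} T. Browning and M. Swarbrick Jones, Counting rational points on del Pezzo surfaces with a conic bundle structure, {\em Acta Arith.} 163 (2014).

\bibitem{Casagrande} C. Casagrande, Rank 2 quasiparabolic vector bundles on $\PP^1$ and the variety of linear subspaces contained in two odd-dimensional quadrics, {\em Math. Z.} 280 (2015).

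\bibitem{Ekedahl} T. Ekedahl, An infinite version of the Chinese remainder theorem, {\em Comment. Math. Univ. St. Paul.} 40 (1991).

\bibitem{ESZB} J. Ellenberg, M. Satriano and D. Zureick-Brown, Heights on stacks and a generalized Batyrev--Manin--Malle conjecture, {\em Forum Math. Sigma} 11 (2023).

\bibitem{FMT} J. Franke, Yu. Manin and Yu. Tschinkel, Rational points of bounded height on Fano varieties, {\em Invent. Math.} 95 (1989).

\bibitem{Gille} P. Gille, Torseurs sur la droite affine, {\em Transform. Groups} 7 (2002).

\bibitem{GO} A. Gorodnik and H. Oh, Rational points on homogeneous varieties and equidistribution of adelic periods, {\em Geom. Funct. Anal.} 21 (2011).

\bibitem{Heinloth} J. Heinloth, Uniformization of $\mathcal G$-bundles, {\em Math. Ann.} 347 (2010).

\bibitem{KY} W. Kim and K. Yeon, On systems of quadratic forms in many variables, arXiv:2611.40098.

\bibitem{Laumon} G. Laumon, Un analogue global du c\^one nilpotent, {\em Duke Math. J.} 57 (1988).

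\bibitem{Mozes} S. Mozes, Reflection processes on graphs and Weyl groups, {\em J. Combin. Theory Ser. A} 53 (1990).

\bibitem{Peyre} E. Peyre, Libert\'e et accumulation, {\em Doc. Math.} 22 (2017).

\bibitem{Ramanan} S. Ramanan, Orthogonal and spin bundles over hyperelliptic curves, {\em Proc. Indian Acad. Sci. Math. Sci.} 90 (1981).

\bibitem{Ramanathan} A. Ramanathan, Deformations of principal bundles on the projective line, {\em Invent. Math.} 71 (1983).

\bibitem{STT} J. Shalika, R. Takloo-Bighash and Yu. Tschinkel, Rational points on compactifications of semi-simple groups, {\em J. Amer. Math. Soc.} 20 (2007).

\bibitem{Sumihiro} H. Sumihiro, Equivariant completion, {\em J. Math. Kyoto Univ.} 14 (1974).

\bibitem{homog} Manin's conjecture for equivariant compactifications of algebraic groups and homogeneous spaces, preprint, arXiv:2612.37749.

\end{thebibliography}

\end{document}
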